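\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bx}{\mathbf{x}}
\DeclareMathOperator{\Var}{Var}
\newtheorem{Theo}{Theorem}
\newtheorem{Lemma}[Theo]{Lemma}
\newtheorem{Prop}[Theo]{Proposition}
\newtheorem{Rmk}[Theo]{Remark}

\begin{document}
\title{The scaling limit of growing random graphs\\ at the birth of the giant component}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Vertices $1,\dots,n$ arrive one at a time, and vertex $j$ links to each $i<j$ independently with probability $\beta i^{-\gamma}j^{\gamma-1}$, where $0\le\gamma<1/2$. This graph has a phase transition of infinite order at $\beta_c=1/4-\gamma/2$. We find the scaling limit of its largest components at the point where the giant component is born. This happens in a window of width $(\log n)^{-3}$ around $\beta_c+\pi^2/(4\beta_c\log^2 n)$. There the component sizes, divided by $\sqrt n$, converge to a marginal of an Aldous--Limic multiplicative coalescent, whose parameters are random and are read off from the critical graph. We also prove a limit theorem at $\beta_c$, and everywhere between $\beta_c$ and the window. Heuristically, a long path in the graph behaves as a spine which follows a Brownian taboo process.

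Keywords: growing random graph, critical window, multiplicative coalescent, Brownian taboo process

MSC 2020 classification: 05C80, 60K35, 60J90, 60F05
\end{abstract}

\section{Introduction}

Fix $\gamma\in[0,1/2)$. For $0<\beta\le 1/2$, let $\G_n(\beta)$ be the graph on $\{1,\dots,n\}$ in which distinct vertices $i$ and $j$ are joined, independently of all other pairs, with probability
\[
p(i,j)=\beta\,(i\wedge j)^{-\gamma}(i\vee j)^{\gamma-1}.
\]
Labels are arrival times, so small vertices are old. The case $\gamma=0$ is Dubins' model, also called the uniformly grown random graph. For $\gamma>0$ the degrees follow a power law, and the graph is the independent-edge version of preferential attachment. We build all these graphs from one family of uniform variables, so that they increase with $n$ and with $\beta$.

Put $\theta=1/2-\gamma$ and $\beta_c=\theta/2$. A component of linear size exists precisely when $\beta>\beta_c$; see \cite{bjr,jmm}. For $\beta\ge\beta_c$, define
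\[
\omega=\sqrt{4\beta_c(\beta-\beta_c)},\qquad \Lambda=\frac{\pi}{\omega},\qquad \sigma(z)=\frac{\sin(\omega z)}{\omega},
\]
where $\Lambda=\infty$ and $\sigma(z)=z$ if $\beta=\beta_c$. The transition is extremely flat. For $\gamma=0$, Riordan \cite{riordan} proved that the giant component has density $e^{-(1+o(1))\Lambda/2}$ as $\beta\downarrow\beta_c$.

For the Erd\H{o}s--R\'enyi graph, Aldous \cite{aldous} described the birth of the giant component by a scaling limit. The corresponding problem for growing graphs has, to our knowledge, remained open. The closest result is due to Jorritsma, Maillard and M\"orters \cite{jmm}. They showed that the largest component has order $\sqrt n/\log n$ throughout a range of $\beta$ of width $(\log n)^{-2}$, and that this range ends in a secondary phase transition. In the present notation, the end point is $\Lambda\sim\log n$. We locate this transition to within its own width and determine the limit law of the components there.

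Let $N_n(v)$ be the size of the component of $\G_n(\beta)$ whose oldest vertex is $v$, with $N_n(v)=0$ if there is no such component. Let $\mathbf N_n=(N_n(v))_{v\ge1}$. The decreasing rearrangement of a sequence $\bx$ is written $\bx^\downarrow$, and we recall that $\bx\mapsto\bx^\downarrow$ is continuous on the nonnegative sequences in $\ell^3$. We write $L_m=\log m$. The letter $C$ stands for a constant that depends only on $\gamma$ and may change from line to line. The symbol $\Rightarrow$ means convergence in law, and $o_p(1)$ denotes a term tending to zero in probability.

\subsection{Main Result}

The limit has two ingredients. The first is a family of laws found by Aldous and Limic \cite{al}. Let $\bc\in\ell^3\setminus\ell^2$ be nonnegative, let $\tau\in\R$, and let $\xi_1,\xi_2,\dots$ be independent standard exponential variables. Consider the process
\[
u\mapsto\tau u+\sum_{v\ge1}\big(c_v\1_{\{\xi_v\le c_vu\}}-c_v^2u\big),\qquad u\ge0.
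\]
Let $\mathcal M(\bc,\tau)$ be the law of the lengths of its excursions above its running infimum, listed in decreasing order. This is the law at time $\tau$ of an eternal multiplicative coalescent.

The second ingredient comes from the critical graph. If $v$ is the oldest vertex of a component $D$ of $\G_m(\beta_c)$, let
\begin{equation}\label{xdef}
x_m(v)=\beta_c\,m^{-\theta}\sum_{i\in D}i^{-\gamma},
\end{equation}
and otherwise let $x_m(v)=0$. Define
\begin{equation}\label{cdef}
c_v=\lim_{m\to\infty}L_m\,x_m(v),\qquad
\Theta=\lim_{m\to\infty}\Big[L_m^2\Big(\beta_c-\sum_v x_m(v)^2\Big)-L_m\Big].
\end{equation}
Proposition \ref{critical} shows that, almost surely, these limits exist and are finite, and that $\bc=(c_v)_{v\geq1}\in\ell^3\setminus\ell^2$.

\begin{Theo}\label{window}
Suppose $\beta=\beta_n>\beta_c$ and $\log n-\Lambda\to t\in\R$. Then
\[
\frac{\mathbf N_n^\downarrow}{\sqrt n}\ \Rightarrow\ 4(1-\gamma)\,\mathbf X\qquad\text{in }\ell^3,
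\]
where, conditionally on $(\bc,\Theta)$, the sequence $\mathbf X$ has law $\mathcal M(\bc,t-\Theta)$.
\end{Theo}

Before the window is reached, the weights $\bc$ are themselves the limit.

\begin{Theo}\label{below}
Suppose $\beta=\beta_n\ge\beta_c$ and $\Lambda-\log n\to\infty$. Then
\[
\frac{\sigma(\log n)}{\sqrt n}\,\mathbf N_n\ \longrightarrow\ 4(1-\gamma)\,\bc\qquad\text{in $\ell^3$, in probability.}
\]
In particular, the size of the largest component of $\G_n(\beta_c)$, multiplied by $(\log n)/\sqrt n$, converges in probability to $4(1-\gamma)\max_vc_v\in(0,\infty)$.
\end{Theo}

\begin{Rmk}\label{rmk}
In terms of $\beta$, the hypothesis of Theorem \ref{window} is
\[
4\beta_c(\beta-\beta_c)=\frac{\pi^2}{(\log n)^2}+\frac{2\pi^2t+o(1)}{(\log n)^3}.
\]
This window is sharp. If $\log n-\Lambda\to-\infty$, then the largest component is of smaller order than $\sqrt n$, by Theorem \ref{below}. If $\log n-\Lambda\to+\infty$, then it is of larger order.
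\end{Rmk}

Both theorems, and the last assertion of the remark, are proved in section \ref{mainsec}.

\subsection{Related work and comments}

The threshold $1/4$ first arose in the question of whether Dubins' graph on all of $\mathbb N$ is connected \cite{kw,shepp,dk}. Callaway et al.\ \cite{chkns} and Dorogovtsev, Mendes and Samukhin \cite{dms} predicted a transition of infinite order for growing graphs. Rigorous results were obtained by Durrett \cite{durrett}, by Bollob\'as, Janson and Riordan \cite{bjr}, and by Riordan \cite{riordan}. For preferential attachment, see Eckhoff, M\"orters and Ortgiese \cite{emo}. Below the threshold, the largest component is a power of $n$, as shown by M\"orters and Schleicher \cite{msch} and, for uniform attachment, by Banerjee, Bhamidi, van der Hofstad and Ray \cite{bbhr}. The latter paper follows the susceptibility and the individual components by martingale methods, as we do at criticality in section \ref{critsec}. The comparison with a branching random walk killed outside an interval of length $\log n$ is central to \cite{jmm}.

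The laws $\mathcal M(\bc,\tau)$ are known to describe critical random graphs with heavy-tailed degrees. Bhamidi, van der Hofstad and van Leeuwaarden \cite{bhl} obtained them for rank-one graphs by exploring from the hubs, and we borrow that idea. In their setting, $c_v$ is deterministic and is proportional to the expected degree of the $v$th hub. Here $\bc$ is generated by the history of the graph. It is present even for $\gamma=0$, when all degrees are $O(\log n)$.

The window has an analogue in the work of Maillard and Schweinsberg \cite{ms} on branching Brownian motion conditioned to survive. They replace the conditioned process by a spine moving as a Brownian taboo process, and weigh the rare excursions of the spine toward the boundary against a small drift. We apply this picture heuristically to paths in a graph. The resulting cubic time scale also occurs in \cite{bbs}.

We prove convergence for each fixed $t$, and not as a process in $t$. We do not compute the law of $(\bc,\Theta)$ in closed form. Models in which attachment depends on the actual degrees are not covered.

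\subsection{A spine confined to an interval}

Fix integers $0\le J<n$, and let $\G_{J,n}$ be the subgraph of $\G_n(\beta)$ induced by $\{J+1,\dots,n\}$. For $\beta\ge\beta_c$, set
\begin{equation}\label{WH}
a=\log(J+\tfrac12),\quad b=\log(n+\tfrac12),\quad \delta=\frac{\arctan(\omega/\theta)}{\omega},\quad W=b-a+2\delta,\quad H=\sigma(W),
\end{equation}
with $\delta=1/\theta$ if $\omega=0$. Since $\omega^2+\theta^2=2\beta\theta$, we have
\begin{equation}\label{delta}
\delta\le1/\theta,\qquad\sigma'(\delta)=\theta\sigma(\delta),\qquad 2\beta\theta\,\sigma(\delta)^2=1.
\end{equation}

\paragraph{The spine.} We can write $p(i,j)=(ij)^{-1/2}\cP(\log i,\log j)$, where $\cP(x,y)=\beta e^{-\theta|x-y|}$. On the logarithmic scale, a sum over paths in $\G_{J,n}$ is therefore close to an average over a random walk with two-sided exponential steps, killed outside $[a,b]$. We call this walk the spine. Regard $\cP$ as an operator on $[a,b]$, and let $\cG=\sum_{k\ge1}\cP^k$. Lemma \ref{green} shows that, if $W<\Lambda$, then
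\begin{equation}\label{Gformula}
\cG(x,y)=\cG(y,x)=\frac{2\beta\theta}{H}\,\sigma(x-a+\delta)\,\sigma(b-y+\delta),\qquad a\le x\le y\le b.
\end{equation}

\paragraph{The taboo process.} Up to the factor $2\beta\theta$, the right side of \eqref{Gformula} is the Dirichlet Green function of $-\partial^2-\omega^2$ on an interval of length $W$. Let $k_s$ be the transition density of the Brownian taboo process on $(0,W)$. This is the Doob transform of killed Brownian motion by $\sin(\pi x/W)$; see \cite{knight}. With $x'=x-a+\delta$ and $y'=y-a+\delta$, formula \eqref{Gformula} is equivalent to
\begin{equation}\label{taboo}
\cG(x,y)=\beta\theta\,\frac{\sin(\pi x'/W)}{\sin(\pi y'/W)}\int_0^\infty e^{(\omega^2-\pi^2/W^2)s/2}\,k_s(x',y')\,ds.
\end{equation}

\paragraph{Approximation of the graph.} We measure components with the three weights
\[
w_0(i)=e^{\theta a}\,i^{\gamma-1},\qquad w_1(i)=He^{-\theta b}\,i^{-\gamma},\qquad w_2(i)=He^{-b/2},
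\]
and write $w_\alpha(D)=\sum_{i\in D}w_\alpha(i)$. The weight $w_0$ governs attachment to older vertices, $w_1$ governs attachment to younger vertices, and $w_2$ counts vertices. The next proposition, proved in section \ref{spinesec}, says that the spine describes $\G_{J,n}$ accurately when $J$ is large. Its bounds do not depend on $n$.

\begin{Prop}\label{moments}
Suppose $\beta\ge\beta_c$, $W<\Lambda$ and $H\ge1$. Let $D$ range over the components of $\G_{J,n}$.
\begin{enumerate}
\item[(i)] For $k\ge3$ and $\alpha_1,\dots,\alpha_k\in\{0,1,2\}$,
\[
\E\sum_Dw_{\alpha_1}(D)\cdots w_{\alpha_k}(D)\le C_k(J+1)^{-1/2}.
\]
\item[(ii)] For $(\alpha,\alpha')\in\{(0,0),(1,1),(0,2)\}$, the sum $\sum_Dw_\alpha(D)w_{\alpha'}(D)$ has variance at most $C(J+1)^{-1/2}$, and its mean is within $C/(J+1)$ of $\Gamma_{\alpha\alpha'}$, where
\[
\Gamma_{00}=\frac{\theta-\beta-\sigma'(W)/H}{\beta^2},\qquad\Gamma_{11}=H^2\Gamma_{00},\qquad\Gamma_{02}=2\theta\sigma(\delta)\int_0^{b-a}\sigma(z+\delta)e^{-z/2}\,dz.
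\]
\end{enumerate}
\end{Prop}

\subsection{Sketch of the argument for Theorem \ref{window} based on excursions}

This subsection is heuristic, and the proofs do not rely on it. Take $J=0$ and $\log n=\Lambda+t$. The exponential rate in \eqref{taboo} is then $\pi^2(t+O(1))/\Lambda^3$, so the relevant paths have length of order $\Lambda^3$. The taboo process spends nearly all of this time at distance of order $\Lambda$ from both ends of its interval. The vertices there are powers of $n$, and different paths do not meet.

Paths do meet when the spine comes close to the old end. By the excursion theory of \cite{lambert}, in the form used in \cite{ms}, the excursions that come within distance $d$ of that end arrive approximately as a Poisson process of rate $\pi^2d/\Lambda^3$. This rate has the same order as the growth rate, which explains the width of the window. Deleting the first $J$ vertices removes the excursions with $d\le\log J$. It makes the graph subcritical as soon as $\log J$ exceeds $t$ by a constant.

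Accordingly, we cut the graph at a slowly growing vertex $K$. The part above $K$ contains the long stretches of the spine. By Proposition \ref{moments}, it links the components of $\G_K$ in an almost deterministic way, with a strength $q$ given by
\[
1/q\approx\beta_c-1/L_K-t/L_K^2.
\]
The part below $K$ contains the rare excursions, and it stays random. Its components have weights close to $c_v/L_K$, and the sum of their squared weights is
\[
S\approx\beta_c-1/L_K-\Theta/L_K^2.
\]
The first two terms cancel in $S-1/q$. What remains is the drift $t-\Theta$ of the limit process.

\section{Proof of Proposition \ref{moments}}\label{spinesec}

We begin with the Green function of the spine.

\begin{Lemma}\label{green}
If $W<\Lambda$, then \eqref{Gformula} holds.
\end{Lemma}

\begin{proof}
Let $F(x,y)$ be the symmetric kernel given by the right side of \eqref{Gformula}. It is positive and continuous, because the arguments of $\sigma$ lie in $(0,\Lambda)$. For $a<y<b$, the function $F(\cdot,y)$ satisfies $(-\partial^2-\omega^2)F=2\beta\theta\,\delta_y$, where $\delta_y$ is the point mass at $y$. Equivalently,
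\[
(\theta^2-\partial^2)F=2\beta\theta(\delta_y+F).
\]
By \eqref{delta}, it also satisfies $F'(a)=\theta F(a)$ and $F'(b)=-\theta F(b)$. The Green function of $\theta^2-\partial^2$ with these boundary conditions is $\cP/(2\beta\theta)$. Hence $F=\cP+\cP F$, and by iteration
\[
F=\cP+\dots+\cP^k+\cP^kF.
\]
So the series $\cG$ converges. Since $F$ is bounded by a multiple of $\cP$, the last term tends to zero, and $F=\cG$.
\end{proof}

For the rest of this section we assume the hypotheses of Proposition \ref{moments}. Let $P$ be the matrix with entries $p(i,j)\1_{\{i\ne j\}}$ on $\{J+1,\dots,n\}$, and let $M=\sum_{k\ge0}P^k$. For real $u\ge J+1/2$, put
\[
h(u)=u^{-1/2}(1+\log u-a).
\]
Comparison with an integral gives
\begin{equation}\label{hsum}
\sup h^2\le\frac{C}{J+1},\qquad\sum_{i>J}\frac{h(i)^2}{i}\le\frac{C}{J+1},\qquad\sum_{i>J}h(i)^k\le C_k(J+1)^{1-k/2}\quad(k\ge3).
\end{equation}
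These sums are dominated by the old end of the interval. They will measure the cost of branching and of loops.

\begin{Lemma}\label{walks}
For all $i,j$ and $\alpha$,
\begin{equation}\label{Mbound}
M(i,j)\le\1_{\{i=j\}}+Ch(i)h(j),\qquad(Mw_\alpha)(i)\le Ch(i).
\end{equation}
For the pairs $(\alpha,\alpha')$ in Proposition \ref{moments}, we have $0\le\Gamma_{\alpha\alpha'}-\langle w_\alpha,Mw_{\alpha'}\rangle\le C/(J+1)$.
\end{Lemma}

\begin{proof}
We first work in the continuum. Extend $p$ and $w_\alpha$ to real arguments by the same formulas, and let $\tilde w_\alpha(x)=e^{x/2}w_\alpha(e^x)$. Thus
\[
\tilde w_0(x)=e^{-\theta(x-a)},\qquad\tilde w_1(x)=He^{-\theta(b-x)},\qquad\tilde w_2(x)=He^{-(b-x)/2}.
\]
Write $\bar x=1+x-a$. Since $\sigma$ is 1-Lipschitz and $H\geq1$, we have $\sigma(z)\le z$ for $z\geq0$, and $\sigma(b-y+\delta)\le H+(y-a+\delta)\le CH\bar y$. By \eqref{Gformula}, for all $x,y\in[a,b]$,
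\[
\cG(x,y)\le C\bar x\bar y,\qquad H\cG(x,y)\le C\bar x(1+b-y),\qquad H\le W\le C\bar x(1+b-x).
\]
The first bound for $\alpha=0$, and the other two for $\alpha=1,2$, give
\begin{equation}\label{contbound}
(\tilde w_\alpha+\cG\tilde w_\alpha)(x)\le C\bar x.
\end{equation}

Next we check that
\begin{equation}\label{Gamma}
\Gamma_{\alpha\alpha'}=\int_a^b(\tilde w_\alpha+\cG\tilde w_\alpha)\,\tilde w_{\alpha'}.
\end{equation}
As $\beta\tilde w_0=\cP(a,\cdot)$, we have $\tilde w_0+\cG\tilde w_0=\cG(a,\cdot)/\beta$. With \eqref{Gformula}, this proves \eqref{Gamma} for $(0,2)$. For $(0,0)$, it shows that the integral equals $(\cG(a,a)-\beta)/\beta^2$. The identity $\sigma(W-\delta)=\sigma(W)\sigma'(\delta)-\sigma'(W)\sigma(\delta)$ and \eqref{delta} give $\cG(a,a)=\theta-\sigma'(W)/H$, as required. The case $(1,1)$ follows by reflecting the interval.

We now compare sums with integrals. Give a walk $(u_0,\dots,u_k)$ the weight
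\[
w_\alpha(u_0)\,p(u_0,u_1)\cdots p(u_{k-1},u_k)\,w_{\alpha'}(u_k).
\]
Summing over integer walks whose consecutive points are distinct gives $\langle w_\alpha,Mw_{\alpha'}\rangle$. Integrating over all real walks in $[J+\frac12,n+\frac12]$ gives $\Gamma_{\alpha\alpha'}$, by \eqref{Gamma} and the substitution $u=e^x$. Once the order of each consecutive pair is fixed, the weight is a constant times $\prod_lu_l^{-\kappa_l}$, with all $\kappa_l\ge0$. For $\kappa\geq0$, monotonicity and convexity give
\begin{equation}\label{cells}
\int_i^{i+1}u^{-\kappa}\,du\le i^{-\kappa}\le\int_{i-1/2}^{i+1/2}u^{-\kappa}\,du.
\end{equation}
Cells belonging to distinct integers are disjoint and ordered as the integers are. So the upper bound in \eqref{cells} yields $\langle w_\alpha,Mw_{\alpha'}\rangle\le\Gamma_{\alpha\alpha'}$. The same argument with both end points held fixed, or with one held fixed, yields
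\[
M(i,j)\le\1_{\{i=j\}}+\frac{\cG(\log i,\log j)}{\sqrt{ij}},\qquad(Mw_\alpha)(i)\le\frac{(\tilde w_\alpha+\cG\tilde w_\alpha)(\log i)}{\sqrt i}.
\]
This proves \eqref{Mbound}.

By the lower bound in \eqref{cells}, the difference $\Gamma_{\alpha\alpha'}-\langle w_\alpha,Mw_{\alpha'}\rangle$ is at most the integral over real walks of two kinds. Those of the first kind visit $[J+\frac12,J+1]\cup[n,n+\frac12]$. Those of the second kind have two consecutive points in one cell $[i,i+1)$, where $p\le1/i$. Split such a walk at the point or step in question and apply \eqref{contbound} to the two halves. The total is at most $C\sup h^2+C\sum_ih(i)^2/i$, and \eqref{hsum} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{moments}]
A union bound over paths gives $\P(i\leftrightarrow j)\le M(i,j)$, where $\leftrightarrow$ denotes connection in $\G_{J,n}$. The tree-graph inequality \cite{an} bounds the probability that $i_1,\dots,i_k$ lie in one component by a sum over the finitely many trees with $k$ labelled leaves and $k-2$ internal nodes of degree three. The leaves are placed at $i_1,\dots,i_k$, the positions of the internal nodes are summed over all vertices, and each edge contributes the connection probability of its end points.

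Sum the leaves against their weights. By \eqref{Mbound}, each leaf gives a factor $Ch$ to its internal node. Each internal edge either identifies its two ends or gives a factor $Ch$ to both. After the identifications, every remaining node carries at least three factors of $h$. Part (i) now follows from \eqref{hsum}.

The van den Berg--Kesten inequality \cite{bk} has the following consequence. If each $\phi_l(D)$ is a product of weights of $D$, then
\begin{equation}\label{BK}
\E\sum_{D_1,\dots,D_k\text{ distinct}}\ \prod_{l=1}^k\phi_l(D_l)\le\prod_{l=1}^k\E\sum_D\phi_l(D).
\end{equation}
Indeed, connections within distinct components use disjoint sets of edges. In particular, $\Var\sum_D\phi(D)\le\E\sum_D\phi(D)^2$, so the variance bound in (ii) follows from (i).

It remains to compare the mean $\sum_{i,j}w_\alpha(i)\P(i\leftrightarrow j)w_{\alpha'}(j)$ with $\langle w_\alpha,Mw_{\alpha'}\rangle$. Let $Z_{ij}$ be the number of self-avoiding paths from $i$ to $j$ in the graph. Splitting a walk at a repeated vertex gives
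\[
M(i,j)-\E Z_{ij}\le\sum_uM(i,u)\,(M(u,u)-1)\,M(u,j).
\]
If $Z_{ij}\ge2$, then each of these paths has a detour, meaning a path in the graph that joins two distinct vertices of it and uses none of its edges. Counting pairs consisting of a path and a detour gives
\[
\E Z_{ij}-\P(i\leftrightarrow j)\le\sum_{u\ne v}M(i,u)\,M(u,v)^2\,M(v,j).
\]
Sum both inequalities against $w_\alpha(i)w_{\alpha'}(j)$. By \eqref{Mbound} and \eqref{hsum}, the total error is at most
\[
C\sum_uh(u)^4+C\Big(\sum_uh(u)^3\Big)^2\le\frac C{J+1}.
\]
Together with Lemma \ref{walks}, this proves (ii).
\end{proof}

\section{The critical graph}\label{critsec}

In this section $\beta=\beta_c$, and $\bx_m=(x_m(v))_{v\ge1}$ is given by \eqref{xdef}. Our aim is the following result.

\begin{Prop}\label{critical}
The limits in \eqref{cdef} exist and are finite almost surely. Moreover, $L_m\bx_m\to\bc$ in $\ell^3$ in probability, and $\bc\notin\ell^2$ almost surely.
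\end{Prop}

\begin{proof}
\underline{Step 1: moment bounds.}
For a component $D$ of $\G_{J,m}$, let $x(D)=\beta_cm^{-\theta}\sum_{i\in D}i^{-\gamma}$. Put
\[
S_k^J(m)=\sum_Dx(D)^k,\qquad U_m^J=L_m^2\big(\beta_c-S_2^J(m)\big)-L_m,
\]
and drop the superscript when $J=0$. Here $H=W=\log\frac{2m+1}{2J+1}+\frac2\theta$ and $\beta_c^2\Gamma_{00}=\beta_c-1/H$. Also $x(D)=\beta_c(1+O(1/m))\,w_1(D)/H$, with a deterministic error factor. Proposition \ref{moments} therefore gives
\begin{equation}\label{Sk}
\E S_k^J(m)\le C_kH^{-k}(J+1)^{-1/2}\quad(k\ge3),\qquad\E\big(S_2^J(m)-\beta_c+1/H\big)^2\le CH^{-4}.
\end{equation}
Since $L_m^2/H-L_m\to\log(J+\frac12)-2/\theta$, it follows that
\begin{equation}\label{UJ}
\limsup_{m\to\infty}\E\big(U_m^J-\log(J+1)\big)^2\le C.
\end{equation}
Using also \eqref{BK}, we obtain, for $m\ge2$,
\begin{equation}\label{mom0}
\E U_m^2\le C,\qquad\E S_4(m)\le CL_m^{-4},\qquad\E S_3(m)^2\le CL_m^{-6},\qquad\E S_2(m)^4\le C.
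\end{equation}

\underline{Step 2: existence of $\Theta$.}
Let $\cF_m$ be generated by $\G_m$. We add vertex $m\geq3$ to $\G_{m-1}$. In this step and the next, $S_k$, $U$ and $L$ without arguments refer to time $m-1$, and
\[
Y=\beta_c-S_2=1/L+U/L^2.
\]
We write $O_*(m^{-3/2})$ for a term bounded by $Cm^{-3/2}(1+S_2)^4$. By \eqref{mom0}, such a term has $L^1$ norm $O(m^{-3/2})$. Note that $S_k\le S_2^{k/2}$ for $k\geq2$.

For a component $D$ of $\G_{m-1}$, let $\tilde x_D=(1-1/m)^\theta x(D)$, and let $I_D$ indicate that $m$ is joined to $D$. We have $\sum_{i\in D}p(i,m)=m^{-1/2}\tilde x_D$. Given $\cF_{m-1}$, the $I_D$ are thus independent, with means $\pi_D$ satisfying
\begin{equation}\label{pi}
m^{-1/2}\tilde x_D-m^{-1}\tilde x_D^2\le\pi_D\le m^{-1/2}\tilde x_D.
\end{equation}
The component containing $m$ has weight $\beta_cm^{-1/2}+A$, where $A=\sum_DI_D\tilde x_D$. Hence
\[
S_2(m)=(1-1/m)^{2\theta}S_2+\frac{\beta_c^2}m+\frac{2\beta_cA}{\sqrt m}+B,\qquad B=\sum_{D\ne D'}I_DI_{D'}\tilde x_D\tilde x_{D'}.
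\]
By \eqref{pi} and the identity $2\theta=4\beta_c$,
\begin{align*}
\E[S_2(m)-S_2\mid\cF_{m-1}]&=\frac{-4\beta_cS_2+(\beta_c+S_2)^2-S_4}m+O_*(m^{-3/2})\\
&=\frac{Y^2-S_4}m+O_*(m^{-3/2}).
\end{align*}
Expanding the squares and using \eqref{pi} again,
\[
\E[A^2\mid\cF_{m-1}]\le\frac{S_3}{m^{1/2}}+\frac{S_2^2}m,\qquad\E[B^2\mid\cF_{m-1}]\le\frac{2S_3^2}m+\frac{4S_3S_2^2}{m^{3/2}}+\frac{S_2^4}{m^2}.
\]
Since $L_m-L=1/m+O(m^{-2})$ and $(LY-1)^2=U^2/L^2$, we conclude that
\begin{align*}
\E[U_m-U\mid\cF_{m-1}]&=\frac1m\Big(L^2S_4-\frac{U^2}{L^2}\Big)+L^2\,O_*(m^{-3/2}),\\
\Var(U_m\mid\cF_{m-1})&\le\frac{CL^4S_3^2}m+L^4\,O_*(m^{-3/2}).
\end{align*}
By \eqref{mom0}, both right sides have $L^1$ norm $O(1/(m\log^2m))$, which is summable. So $U_m$ is the sum of an $L^2$-bounded martingale and the partial sums of an almost surely absolutely convergent series. It converges almost surely, and its limit is $\Theta$.

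\underline{Step 3: existence of $c_v$.}
Let $X_m$ be the weight of the component of $\G_m$ that contains $v$. For $m>v$, the upper bound in \eqref{pi} gives
\[
\E[X_m\mid\cF_{m-1}]\le X_{m-1}\Big(1-\frac1m\Big)^\theta\Big(1+\frac{\beta_c+S_2}m\Big)\le X_{m-1}e^{-Y/m}.
\]
As $L_m/L\le\exp(1/((m-1)L))$, it follows that
\[
\E[L_mX_m\mid\cF_{m-1}]\le LX_{m-1}e^{\varepsilon_m},\qquad\varepsilon_m=\frac1{m(m-1)L}+\frac{|U|}{mL^2}.
\]
The $\varepsilon_m$ are predictable, and they are almost surely summable by Step 2. The nonnegative supermartingale $L_mX_m\exp(-\sum_{j\le m}\varepsilon_j)$ converges, and so $L_mX_m$ has a finite limit. Now $x_m(v)$ is $X_m$ times the indicator that $v$ is the oldest vertex of its component. This indicator is nonincreasing in $m$, so $c_v$ exists.

\underline{Step 4: summability.}
A component of $\G_m$ whose oldest vertex exceeds $J$ is also a component of $\G_{J,m}$. Hence
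\begin{equation}\label{tailS}
\sum_{v>J}x_m(v)^k\le S_k^J(m).
\end{equation}
With $k=3$, \eqref{Sk} gives $\limsup_m\E\sum_{v>J}(L_mx_m(v))^3\le C(J+1)^{-1/2}$. By Fatou's lemma, the same bound holds for $\E\sum_{v>J}c_v^3$. Together with Step 3, this proves convergence in $\ell^3$ in probability.

With $k=2$, \eqref{tailS} says that $U_m+\sum_{v\le J}(L_mx_m(v))^2\ge U_m^J$. Let $m\to\infty$ and use \eqref{UJ} and Chebyshev's inequality. For $J\ge1$, we get
\[
\P\Big(\Theta+\sum_{v\le J}c_v^2<\tfrac12\log(J+1)\Big)\le\frac C{\log^2(J+1)}.
\]
Letting $J\to\infty$ shows that $\sum_vc_v^2=\infty$ almost surely.
\end{proof}

\section{Exponential clocks and passage times}\label{clocksec}

We need three facts about explorations driven by exponential clocks. Such encodings are standard for multiplicative random graphs; see \cite{al,limic}. All the variables $\xi_v$ and $\eta_D$ in this section are independent standard exponentials.

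\begin{Lemma}\label{LLN}
For nonnegative numbers $y_v,z_v$ and $s_0>0$,
\[
\E\sup_{s\le s_0}\Big|\sum_vz_v\big(\1_{\{\xi_v\le y_vs\}}-y_vs\big)\Big|\le2\Big(s_0\sum_vz_v^2y_v\Big)^{1/2}+s_0^2\sum_vz_vy_v^2.
\]
\end{Lemma}

\begin{proof}
The process $\1_{\{\xi_v\le y_vs\}}-(y_vs\wedge\xi_v)$ is a martingale with variance at most $y_vs$. The remainder $(y_vs-\xi_v)^+$ is nondecreasing in $s$ and has mean at most $(y_vs)^2$. Apply Doob's inequality to the sum of the martingale parts.
\end{proof}

Given weights $x_1,\dots,x_K\ge0$, put
\begin{equation}\label{gk}
g_k(r)=\sum_{v\le k}x_v+\sum_{v>k}x_v\1_{\{\xi_v\le x_vr\}}.
\end{equation}

\begin{Lemma}\label{explore}
\begin{enumerate}
\item[(i)] Consider a finite bipartite graph with left vertices $1,\dots,K$ and right vertices $D$ of weights $y_D$. Suppose $v$ and $D$ are joined independently with probability $1-e^{-x_vy_D}$. Let
\[
f(s)=\sum_Dy_D\1_{\{\eta_D\le y_Ds\}},\qquad r_k=\min\{r\ge0:f(g_k(r))\le r\},\qquad s_k=g_k(r_k).
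\]
Jointly in $k$, the set of right vertices connected to $\{1,\dots,k\}$ has the law of $\{D:\eta_D\le y_Ds_k\}$.
\item[(ii)] Consider the graph on $\{1,\dots,K\}$ in which $u$ and $v$ are joined independently with probability $1-e^{-qx_ux_v}$. Jointly in $k$, the total weight of the components that meet $\{1,\dots,k\}$ has the law of $\min\{s\geq0:g_k(qs)\le s\}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For (i), process the discovered vertices one at a time. Let $s$ and $r$ be the total weights of the left and right vertices processed so far. Declare $D$ discovered once $\eta_D\le y_Ds$, and declare $v$ discovered once $\xi_v\le x_vr$. Whenever no discovered vertex is waiting, declare the smallest undiscovered left vertex discovered. By the memoryless property, processing a vertex discovers each undiscovered vertex on the other side independently with the correct edge probability. So this procedure has the law of an exploration of the graph.

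When the components of $1,\dots,k$ have just been completed, we have $s=g_k(r)$ and $r=f(s)$. Suppose $f(g_k(r'))\le r'$. Then induction on the steps up to that moment shows that $r\le r'$ and $s\le g_k(r')$ throughout. Hence the final value of $r$ is $r_k$. Part (ii) is the same argument with a single counter $s$, where $v$ is discovered once $\xi_v\le qx_vs$.
\end{proof}

For a nonnegative sequence $\bc\in\ell^3$, a number $\tau\in\R$ and $k\geq1$, define
\begin{equation}\label{Vk}
V_k^{\bc,\tau}(u)=\tau u+\sum_{v\le k}(c_v-c_v^2u)+\sum_{v>k}\big(c_v\1_{\{\xi_v\le c_vu\}}-c_v^2u\big).
\end{equation}
The series converges by Lemma \ref{LLN}. Let $T_k=\inf\{u\ge0:V_k^{\bc,\tau}(u)<0\}$ and $T_0=0$.

\begin{Lemma}\label{passage}
Let $\bc\in\ell^3\setminus\ell^2$ be nonnegative and deterministic, and let $\tau\in\R$.
\begin{enumerate}
\item[(i)] Each $T_k$ is finite almost surely. Suppose $\bc^n\to\bc$ in $\ell^3$ and $\tau_n\to\tau$, and suppose the random functions $e_n$ tend to zero locally uniformly in probability. Then
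\[
\inf\{u\geq0:V_k^{\bc^n,\tau_n}(u)+e_n(u)\le0\}\to T_k\quad\text{in probability.}
\]
\item[(ii)] The decreasing rearrangement of $(T_k-T_{k-1})_{k\ge1}$ has law $\mathcal M(\bc,\tau)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Write $V=V_k^{\bc,\tau}$. We have $\Var V(u)\le u\sum c_v^3$. Also $\E V(u)/u\to-\infty$ as $u\to\infty$, by monotone convergence and because $\sum c_v^2=\infty$. So $T_k<\infty$.

Let $T'=\inf\{u:\inf_{[0,u]}V\le0\}$. We claim that $T'=T_k$ almost surely. Before the jump time $\xi_v/c_v$, the process $V$ agrees with a process independent of $\xi_v$. Hence $T'$ is almost surely not a jump time, and $V(T')=0$. Realize $\xi_v/c_v$ as the first point of a Poisson process $\Pi_v$ of rate $c_v$, and let
\[
\mathcal L(u)=\tau u+\sum_vc_v(\Pi_v(u)-c_vu).
\]
This is a L\'evy process, and it has unbounded variation because $\sum c_v^2=\infty$. By Rogozin's theorem \cite{rogozin}, such a process takes negative values at arbitrarily small times. The difference $\mathcal L-V$ is nondecreasing. The strong Markov property at $T'$ therefore shows that $V$ becomes negative immediately after $T'$, which proves the claim.

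Thus $\inf_{[0,u]}V$ is positive for $u<T_k$ and negative for $u>T_k$. To finish (i), it suffices to show that $\inf_{[0,u]}V_k^{\bc^n,\tau_n}\to\inf_{[0,u]}V$ in probability for each fixed $u$. If the series \eqref{Vk} is cut off at $v=J$, this holds almost surely, since the finitely many jump sizes and jump times converge. By Lemma \ref{LLN} and the convergence in $\ell^3$, the terms with $v>J$ are uniformly small in probability when $J$ is large.

For (ii), let $\Sigma_K=\sum_{v\le K}c_v^2$. Consider the graph of Lemma \ref{explore}(ii) with $x_v=c_v/\Sigma_K$ for $v\le K$ and $q=\Sigma_K+\tau$. Proposition 7 of \cite{al} includes the following statement. Write $\sigma_j=\sum_vx_v^j$, and suppose that
\[
\sigma_2\to0,\qquad x_v^\downarrow/\sigma_2\to c_v^\downarrow\ \text{ for each $v$},\qquad\sigma_3/\sigma_2^3\to\sum_vc_v^3.
\]
If $q=1/\sigma_2+\tau$, then the ordered component weights converge in law in $\ell^2$ to $\mathcal M(\bc,\tau)$. These hypotheses hold here as $K\to\infty$, since $\sigma_2=1/\Sigma_K$.

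On the other hand, put $u=qs/\Sigma_K$. Then $\Sigma_K(g_k(qs)-s)$ is the process \eqref{Vk} for the sequence $(c_1,\dots,c_K,0,\dots)$ and the drift $\Sigma_K-\Sigma_K^2/q$. This drift tends to $\tau$, and $q/\Sigma_K\to1$. By part (i) and Lemma \ref{explore}(ii), the weights of the components with smallest vertices $1,2,\dots$ converge to $(T_k-T_{k-1})_{k\ge1}$ in the sense of finite-dimensional distributions.

Finally, fix $J$ with $\Sigma_J>\tau$. By the tree-graph inequality, the expected sum of the cubed weights of the components that avoid $\{1,\dots,J\}$ is at most
\[
\frac{\sum_{v>J}x_v^3}{\big(1-q\sum_{v>J}x_v^2\big)^3}\ \longrightarrow\ \frac{\sum_{v>J}c_v^3}{(\Sigma_J-\tau)^3}\qquad(K\to\infty).
\]
This limit tends to zero as $J\to\infty$, so the convergence holds in $\ell^3$. Comparing the two limits proves (ii).
\end{proof}

\section{The largest components}\label{mainsec}

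\begin{proof}[Proof of Theorems \ref{window} and \ref{below}]
We treat the two theorems together for as long as possible. In the setting of Theorem \ref{window}, let $R_n=1$ and $K=\lfloor\log n\rfloor$. In the setting of Theorem \ref{below}, let $R_n=\sigma(\log n)$ and $K=\lfloor R_n\rfloor$. Since $\sigma(z)\ge\frac2\pi\min(z,\Lambda-z)$ on $[0,\Lambda]$, in both cases we have
\begin{equation}\label{Kprop}
K\to\infty,\qquad K\le\log n,\qquad\omega=O(1/K),\qquad\beta-\beta_c=O(1/K^2).
\end{equation}
Write $L=\log K$.

\underline{Step 1: components with no old vertex.}
Fix a large $J$ and consider $\G_{J,n}$. In the setting of Theorem \ref{window}, both $\Lambda-W$ and $H$ converge to $\log(J+\frac12)-t-2/\theta$, which exceeds $1$. In the setting of Theorem \ref{below}, we have $W<\Lambda$ for large $n$, and $H\sim R_n$. A component whose oldest vertex exceeds $J$ is a component of $\G_{J,n}$. So Proposition \ref{moments}(i), applied to $w_2^3$, gives
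\begin{equation}\label{tight}
\limsup_{n\to\infty}\E\sum_{v>J}\Big(\frac{R_nN_n(v)}{\sqrt n}\Big)^3\le CJ^{-1/2}.
\end{equation}
It is therefore enough to find the joint limit, for finitely many $k$, of
\[
Z_n(k)=\frac{R_n}{\sqrt n}\sum_{v\le k}N_n(v).
\]
The sum here is the number of vertices connected to $\{1,\dots,k\}$.

\underline{Step 2: reduction to a bipartite graph.}
We change the model in two ways. Each change alters the joint law of $\G_K(\beta_c)$ and $\G_n(\beta)$ by $o(1)$ in total variation.

First, we use $\beta_c$ in place of $\beta$ for the edges within $\{1,\dots,K\}$. The expected number of edges affected is $O(K(\beta-\beta_c))$, which tends to zero.

Second, for $i\le K<j$ we use $1-e^{-p(i,j)}$ in place of $p(i,j)$. For these pairs, $p(i,j)\le K^{-1/2}$ and $\sum p(i,j)^2\le C$. The squared Hellinger distance between the two product measures is thus at most $C\sum p(i,j)^3\le CK^{-1/2}$.

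Let $x_v=x_K(v)$ as in \eqref{xdef}. For each component $D$ of $\G_{K,n}$, let
\[
y_D=\frac\beta{\beta_c}K^\theta\sum_{j\in D}j^{\gamma-1}.
\]
Condition on $\G_K(\beta_c)$ and on $\G_{K,n}$, which are independent. In the modified model, the component of $\G_K(\beta_c)$ with oldest vertex $v$ is joined to $D$ with probability $1-e^{-x_vy_D}$, independently over all pairs. This is the setting of Lemma \ref{explore}(i), and we adopt its notation. We realize the graphs $(\G_m(\beta_c))_{m\geq1}$, the graph $\G_{K,n}$ and the clocks independently, using the same $\xi_v$ for all $n$.

\underline{Step 3: the young side.}
From now on, $W$, $H$, $w_\alpha$ and $\Gamma_{\alpha\alpha'}$ refer to $\G_{K,n}$. Put $q=\Gamma_{00}$. By \eqref{Kprop}, we have $2\delta=1/\beta_c+O(1/K^2)$.

In the setting of Theorem \ref{window}, let $t_n=\log n-\Lambda$. Then $W=\Lambda-d$, where $d=L-t_n-1/\beta_c+O(1/K)$. Therefore $H=\sigma(d)\sim L$, and
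\[
-\sigma'(W)/H=\omega\cot(\omega d)=1/d+O(1/K).
\]
This gives $q=(\beta_c+1/d)/\beta_c^2+O(1/K)$, and so
\begin{equation}\label{q1}
\frac1q=\beta_c-\frac1{d+1/\beta_c}+O(1/K)=\beta_c-\frac1L-\frac{t+o(1)}{L^2}.
\end{equation}
In the setting of Theorem \ref{below}, we have $W<\Lambda$ and $|H-R_n|\le L+C$. So $H\sim R_n\sim K$, and
\begin{equation}\label{q2}
1/q=\beta_c+O(1/K).
\end{equation}
In both cases Proposition \ref{moments} applies for large $n$. By dominated convergence,
\[
\Gamma_{02}\to2\int_0^\infty\Big(z+\frac1\theta\Big)e^{-z/2}\,dz=\frac{4(1-\gamma)}{\beta_c}.
\]

We have $y_D=(1+O(1/K))w_0(D)$, with a deterministic error factor. Let $z_D=w_2(D)=H|D|/\sqrt{n+1/2}$. By Proposition \ref{moments}, the expectations of $\sum y_D^3$, $\sum z_Dy_D^2$ and $\sum z_D^2y_D$ are $O(K^{-1/2})$. Moreover, $\sum y_D^2-q$ and $\sum z_Dy_D-\Gamma_{02}$ have $L^2$ norm $O(K^{-1/4})$. Apply Lemma \ref{LLN} conditionally on $\G_{K,n}$, with $s_0=L^2$. Uniformly in $s\le L^2$, we obtain
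\begin{equation}\label{flin}
f(s)=qs+K^{-1/5}o_p(1),\qquad\sum_Dz_D\1_{\{\eta_D\le y_Ds\}}=\Gamma_{02}\,s+o_p(1).
\end{equation}
The at most $K$ old vertices make a negligible contribution to $Z_n(k)$. Hence, by Lemma \ref{explore}(i), on the event $s_k\le L^2$ we may write
\begin{equation}\label{Zn}
Z_n(k)=\frac{R_n}H\Big(\Big(\frac{4(1-\gamma)}{\beta_c}+o(1)\Big)s_k+o_p(1)\Big)+o(1).
\end{equation}

\underline{Step 4: the old side, in the window.}
Let $S=\sum_vx_v^2$, $\bc^n=L\bx_K$ and $\tau_n=L^2(S-1/q)$. By Proposition \ref{critical}, $\bc^n\to\bc$ in $\ell^3$ in probability, and almost surely
\begin{equation}\label{Sexp}
S=\beta_c-\frac1L-\frac{\Theta+o(1)}{L^2}.
\end{equation}
In the setting of Theorem \ref{window}, \eqref{q1} and \eqref{Sexp} give $\tau_n\to t-\Theta$. Comparing \eqref{gk} with \eqref{Vk}, we have the identity
\begin{equation}\label{gV}
L\Big(g_k(Lu)-\frac{Lu}q\Big)=V_k^{\bc^n,\tau_n}(u).
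\end{equation}
By Lemma \ref{LLN}, the right side is bounded in probability, uniformly for $u$ in a compact set. On such a set, $g_k(Lu)\le L^2$ with probability tending to one. So \eqref{flin} gives, locally uniformly in $u$,
\[
\frac Lq\big(f(g_k(Lu))-Lu\big)=V_k^{\bc^n,\tau_n}(u)+o_p(1).
\]
The first time at which the left side is nonpositive is $r_k/L$.

Every subsequence has a further subsequence along which $\bc^n\to\bc$ in $\ell^3$, and the error term tends to zero locally uniformly, almost surely. Along it we condition on the critical graphs and apply Lemma \ref{passage}(i). It follows that $r_k/L\to T_k$ in probability, where $T_k$ is defined from $\bc$ and $\tau=t-\Theta$. By \eqref{gV}, we then have $s_k/L\to\beta_cT_k$. Since $H\sim L$ and $R_n=1$, \eqref{Zn} yields
\[
Z_n(k)\to4(1-\gamma)\,T_k\quad\text{in probability.}
\]
Returning to the original model and using \eqref{tight}, we conclude that
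\begin{equation}\label{labelled}
\mathbf N_n/\sqrt n\ \Rightarrow\ 4(1-\gamma)\,(T_k-T_{k-1})_{k\ge1}\qquad\text{in }\ell^3.
\end{equation}
Taking decreasing rearrangements and applying Lemma \ref{passage}(ii) proves Theorem \ref{window}.

\underline{Step 5: the old side, below the window.}
In the setting of Theorem \ref{below}, \eqref{q2} and \eqref{Sexp} give $L(S-1/q)\to-1$. From \eqref{gk},
\[
L\Big(g_k(r)-\frac rq\Big)=\sum_{v\le k}(Lx_v-Lx_v^2r)+\sum_{v>k}Lx_v\big(\1_{\{\xi_v\le x_vr\}}-x_vr\big)+L\Big(S-\frac1q\Big)r.
\]
Since $L^2\sum_vx_v^3\to0$ in probability, Lemma \ref{LLN} shows that the second sum tends to zero, locally uniformly in $r$. So the whole expression converges in probability to $c_1+\dots+c_k-r$, locally uniformly. By \eqref{flin}, the same is true of $(L/q)(f(g_k(r))-r)$. Hence
\[
r_k\to c_1+\dots+c_k,\qquad s_k\to\beta_c(c_1+\dots+c_k)
\]
in probability. As $H\sim R_n$, \eqref{Zn} now gives
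\[
Z_n(k)-4(1-\gamma)\sum_{v\le k}Lx_K(v)\to0\quad\text{in probability.}
\]
This statement involves only the joint law of $\G_K(\beta_c)$ and $\G_n(\beta)$. By Step 2, it holds in the original model as well. There $Lx_K(v)\to c_v$ almost surely. Together with \eqref{tight}, this proves Theorem \ref{below}. The maximum of $\bc$ is positive and finite because $\bc\in\ell^3\setminus\ell^2$.
\end{proof}

It remains to justify the last assertion of Remark \ref{rmk}. The largest entry of the limit in \eqref{labelled} is at least $4(1-\gamma)T_k/k$. By \eqref{Vk}, we have $T_k\to\infty$ as $t\to\infty$ on the event $c_1+\dots+c_k>0$, and the probability of this event tends to one as $k\to\infty$. Since $\G_n(\beta)$ increases with $\beta$, the size of the largest component divided by $\sqrt n$ tends to infinity in probability whenever $\log n-\Lambda\to+\infty$.

\end{document}
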